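\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[CMC foliations up to dimension four]
{The sharp mean curvature bound for CMC foliations up to dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study codimension one foliations of a complete Riemannian $n$-manifold, with sectional curvatures in $[-1,1]$, in which each leaf has constant mean curvature $H$. In 2008, Meeks, P\'erez, and Ros conjectured that $|H|\le 1$. We prove this for $C^2$ foliations when $n\le4$. To our knowledge, the case $n=4$ was open even in hyperbolic space. The range $n\le4$ is optimal.

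The main tool is a Hardy inequality on the foliation, resembling the one introduced by Cabr\'e for the level sets of stable solutions to semilinear equations. It forces the leaves of almost maximal mean curvature to have one end, and in dimension $4$ we show that this is impossible.
\end{abstract}

\maketitle

\section{Introduction and results}

Let $N$ be a complete connected smooth Riemannian manifold of dimension $n\ge2$, with sectional curvature $K$. A \emph{CMC foliation} of $N$ is a codimension one foliation $\F$, of class $C^2$, each of whose leaves has constant mean curvature. The constant may depend on the leaf. The leaves are smooth and complete, but they need not be closed subsets of $N$.

Throughout the paper $m=n-1$, $\nu$ is a unit normal to the leaves, $A$ is their second fundamental form, and
\[
h=\diverg\nu=mH
\]
is the sum of their principal curvatures. Thus horospheres of $\HH^n$ have $|H|=1$. Locally, the leaves are the level sets of a solution to $\diverg(\nabla u/|\nabla u|)=f(u)$, for some function $f$ on which nothing is assumed.

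Meeks, P\'erez, and Ros \cite[Conjecture 5.1(2)]{MPR1} conjectured that, for every CMC foliation,
\begin{equation}\label{conj}
|K|\le1\ \text{ in }N\qquad\Longrightarrow\qquad |H|\le 1\ \text{ in }N.
\end{equation}
Here we determine the dimensions in which \eqref{conj} is true.

\subsection{Available results}
Barbosa, Kenmotsu, and Oshikiri \cite{BKO} proved that CMC foliations of closed manifolds with $\Ric\ge0$ are totally geodesic. For closed $N$, \eqref{conj} holds in all dimensions; see Meeks and P\'erez \cite{MP} and Sampaio and da Silva \cite{SS1}.

In the noncompact case, \cite[Corollary 5.10]{MPR1} gives \eqref{conj} in $\HH^3$. For $n=4,5$ and $N$ homogeneously regular, \cite[Theorem 5.23]{MPR1} bounds $|H|$ by a dimensional constant. Recently, Sampaio and da Silva \cite{SS2} have shown that CMC foliations of $\R^n$ are minimal, and in \cite{SS3} they study bounds for $H$ when $K$ is bounded below.

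The approach of \cite{MPR1} is to pass to a leaf of maximal mean curvature, which is stable, and then to use a nonexistence theorem for stable hypersurfaces. In $\HH^4$, the theorems of this kind in \cite{Ch,ENR} require $|H|$ to exceed a constant larger than $1$. In fact, the rigidity of stable surfaces with $|H|\ge1$ in $\HH^3$ does not extend to $\HH^4$; see Wang \cite{W}, and also Gaia, Mazzeo, and Miranda \cite{GMM}. We will therefore use the whole foliation, and not only one of its leaves.

\subsection{New results and description of their proof}
Our main result is the following.

\begin{theorem}\label{main}
Let $\F$ be a CMC foliation of a complete Riemannian $n$-manifold with $|K|\le1$. Assume that $2\le n\le4$.

Then, every leaf of $\F$ satisfies $|H|\le1$.
\end{theorem}

There is no hypothesis on the injectivity radius of $N$ or on the properness of the leaves. We do not treat the merely topological foliations also allowed in \cite{MPR2}. Horospheres show that the constant $1$ is sharp. So is the range of dimensions:

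\begin{proposition}\label{example}
For every $n\ge5$ there is a complete metric on $\R^n$ with $-1\le K\le-1/2$ which admits a $C^\infty$ CMC foliation with $H>1$ on all leaves. For odd $n$ the metric is hyperbolic.
\end{proposition}

The idea of integrating over the whole foliation comes from the work of Cabr\'e \cite{Cab} on stable solutions to $-\Delta u=f(u)$. He integrates by parts on all the level sets of $u$ at once, against a singular power of the distance to a point. This gives a Hardy inequality in which the foliation enters only through $h=\diverg\nu$ and through a favourable term measuring the angle between $\nu$ and the gradient of the distance. He then compares $h$ with the full curvature by means of $h^2\le m|A|^2$. Our main tool is an inequality of a similar form, with the distance to a leaf in place of the distance to a point. It holds in every dimension, and $h$ need not be constant on the leaves.

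\begin{theorem}\label{hardy}
Let $E$ be a complete connected Riemannian $n$-manifold with nonempty smooth boundary and $\Ric\ge-m$. Let $\nu$ be a $C^1$ unit vector field on $E$ which is the outer normal on $\partial E$, and let $h=\diverg\nu$. Assume that $h\ge c>m$ on $\partial E$, and set
\[
a=c^2/m-m,\qquad d=\dist(\cdot,\partial E),\qquad d_\delta=d+\delta .
\]

Then $d\le c/a$ and, for all $\delta>0$ and all compactly supported Lipschitz functions $\eta$ (not necessarily vanishing on $\partial E$),
\begin{equation}\label{H1}
\int_E (ad+c-h)\frac{\eta^2}{d_\delta^2}+\frac12\int_E|\nu+\nabla d|^2\frac{\eta^2}{d_\delta^3}
\le 2\int_E\frac{|\nabla\eta|^2}{d_\delta}.
\end{equation}

In addition, there is $\e_0>0$, depending only on $n$ and $c$ and uniform for $c$ in compact subsets of $(m,\infty)$, such that if $0<\e\le\e_0$ and $h\le c+\e$ in $E$, then
\begin{equation}\label{H2}
\int_{\partial E}\eta^2\le C(n,c,\e)\int_E|\nabla\eta|^2 .
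\end{equation}
\end{theorem}

Since the supremum of $h$ may not be attained, we must allow the error $\e$. The angle term in \eqref{H1} is what absorbs it, with no restriction on the size of the support of $\eta$.

To prove Theorem \ref{main} for $n=4$, we assume $\sup h>3$ and consider the leaves on which $h$ is almost maximal. There are three steps.
\begin{itemize}
\item These leaves are almost stable on large balls. Hence they can be cut along spheres of bounded diameter, by the $\mu$-bubble method of Gromov \cite{Gr} and Chodosh and Li \cite{CL2,CL3}.
\item The spheres exclude vanishing cycles. By a theorem of Novikov \cite{Nov}, in a suitable covering the leaves are simply connected and separating.
\item By \eqref{H2}, a sphere cannot cut off a large compact piece from a leaf. Thus some sphere has two noncompact sides. Pushing the leaf inwards as far as possible, we find another leaf which violates \eqref{H2}.
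\end{itemize}
The combination of $\mu$-bubbles with a count of ends was used for stable minimal hypersurfaces by Chodosh, Li, and Stryker \cite{CLS}.

\section{The geometric Hardy inequality}

\begin{proof}[Proof of Theorem \ref{hardy}]
Since $|\nu|=1$, on $\partial E$ the function $h$ is the sum of the principal curvatures of $\partial E$. We use the Riccati equation for the level sets of $d$, together with $(\Delta d)^2\le m|D^2d|^2$. This gives the usual comparison $\Delta d\le-y(d)$, in the sense of distributions in the interior of $E$, where $y'=y^2/m-m$ and $y(0)=c$. Since $y'\ge ay^2/c^2\ge a$, the function $y$ blows up no later than $c/a$. Hence
\[
d\le c/a\qquad\text{and}\qquad \Delta d\le-c-ad .
\]

Let $Y=\nu+\nabla d$. Almost everywhere we have
\begin{equation}\label{angle}
Y\cdot\nabla d=1+\nu\cdot\nabla d=|Y|^2/2 .
\end{equation}
For every Lipschitz $\varphi\ge0$ with compact support in the interior of $E$,
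\begin{equation}\label{weak}
\int_E(ad+c-h)\varphi\le\int_EY\cdot\nabla\varphi .
\end{equation}
The field $Y$ is continuous near $\partial E$ and vanishes on it. Thus, multiplying $\varphi$ by $\min\{1,(d/t-1)^+\}$ and letting $t\downarrow0$, we see that \eqref{weak} also holds when the support of $\varphi$ meets $\partial E$. For $\varphi=\eta^2/d_\delta^2$, \eqref{angle} gives
\[
Y\cdot\nabla\varphi=-|Y|^2\frac{\eta^2}{d_\delta^3}+\frac{2\eta\, Y\cdot\nabla\eta}{d_\delta^2}
\le-\frac12|Y|^2\frac{\eta^2}{d_\delta^3}+2\frac{|\nabla\eta|^2}{d_\delta},
\]
and \eqref{H1} follows.

Assume now $h\le c+\e$. Take $\delta=\e/a$ and $X=c/a+\delta$, so that $\delta\le d_\delta\le X$. Write
\[
I=\int_E\frac{\eta^2}{d_\delta},\qquad J=\int_E\frac{|\nabla\eta|^2}{d_\delta},\qquad Z=\int_E|Y|^2\frac{\eta^2}{d_\delta^3}.
\]
Since $ad+c-h\ge ad_\delta-2a\delta$, \eqref{H1} yields
\begin{equation}\label{H3}
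aI+\frac Z2\le2J+2a\int_E\frac{\delta\,\eta^2}{d_\delta^2}.
\end{equation}
To bound the last integral, let $G(d)=(\delta/d_\delta)^{1/4}-\delta/d_\delta$. Then
\[
G(0)=0,\qquad 0\le G\le\frac{\delta^{1/4}X^{3/4}}{d_\delta},\qquad
\frac{\delta}{d_\delta^2}-\frac1{4d_\delta}\le G'\le\frac{\delta}{d_\delta^2}.
\]
By \eqref{angle}, the identity $\int_E\diverg(G\eta^2\nu)=0$ reads
\[
\int_EG'\eta^2=\frac12\int_EG'|Y|^2\eta^2+\int_EG\,(h\eta^2+2\eta\,\nu\cdot\nabla\eta).
\]
Therefore
\[
\int_E\frac{\delta\,\eta^2}{d_\delta^2}\le\frac I4+\frac{\delta X}2Z+\delta^{1/4}X^{3/4}\big((c+\e+1)I+J\big).
\]
Inserting this in \eqref{H3}, we get $aI\le12J$ if $\e$ is small enough. In particular, $\int_E\eta^2\le(12X/\e)\int_E|\nabla\eta|^2$. Since $\int_{\partial E}\eta^2=\int_E(h\eta^2+2\eta\,\nu\cdot\nabla\eta)$, we conclude \eqref{H2}.
\end{proof}

\section{Curvature and stability of the leaves}

In this section and the next two, $\F$ and $N$ are as in Theorem \ref{main}. Passing to the universal cover, we assume that $N$ is simply connected, so that $\nu$ is globally defined. We write $|\cdot|$ for the volume of a set in its own dimension.

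We first use $\nu$ as a calibration, a classical device for foliations; see for instance \cite{MPR3}.

\begin{lemma}\label{calib}
Assume $|K|\le\kappa\le1$. Let $\Sigma$ be a manifold with a local isometry into a leaf on which $h=c$. Let $0\le\varphi\le1$ be Lipschitz with compact support in $\Sigma$. Suppose that $|A|\le M$ on this support, and that $h\le c+\e$ within distance $1$ of its image in $N$.

Then, for $0<t\le t_0$,
\begin{equation}\label{calibeq}
\int_\Sigma(|A|^2-m\kappa)\varphi^2\le\int_\Sigma|\nabla\varphi|^2+Ct\int_\Sigma(\varphi^2+|\nabla\varphi|^2)+\frac{4\e}t\int_\Sigma\varphi,
\end{equation}
where $t_0$ and $C$ depend only on $M$.
\end{lemma}

\begin{proof}
Over the support of $\varphi$, the map $(x,s)\mapsto\exp_x(-s\nu)$ is an immersion for $0\le s\le t_0$. It pulls back the metric to $ds^2+g_s$, with $g_s=(1+O(s))g_0$. Its Jacobian satisfies $\partial_s\mathcal J=-h_s\mathcal J$, where $h_s$ is the trace of the second fundamental form of the parallel hypersurface. By the Riccati equation,
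\[
h_s\ge c+(|A|^2-m\kappa)s-Cs^2 .
\]
We apply the divergence theorem to the pull-back of $\nu$ in $\{0<s<t\varphi(x)\}$, and bound its flux through the graph of $t\varphi$ by the area of the graph. This gives
\[
|\{\varphi>0\}|\le\int_{\{\varphi>0\}}\mathcal J(x,t\varphi)+\frac{t^2}2(1+Ct)\int_\Sigma|\nabla\varphi|^2+(c+\e)\int_\Sigma\int_0^{t\varphi}\mathcal J\,ds .
\]
Now $\mathcal J(x,t\varphi)=1-\int_0^{t\varphi}h_s\mathcal J\,ds$ and $(c+\e-h_s)\mathcal J\le2\e-(|A|^2-m\kappa)s+Cs^2$. Integrating in $s$ and dividing by $t^2/2$, we obtain \eqref{calibeq}.
\end{proof}

Next we bound $|A|$ by the blow-up argument of \cite[Section 4]{MPR2}. We need two known facts.

(a) A complete two-sided CMC immersion in $\R^n$, $n\le4$, such that $\int|A|^2\varphi^2\le\int|\nabla\varphi|^2$ for all $\varphi\in C^1_c$, has $A\equiv0$. For $n=4$ this is proved in \cite{CL1} if $H=0$, and in \cite{Ch,ENR} if $H\ne0$. Lower dimensions follow by taking products with $\R$.

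(b) Consider pointed complete manifolds with $\sup|K|\to0$, and CMC hypersurfaces through the base points with $|A|\le2$ on balls whose radii tend to infinity. After lifting by the exponential map and taking a subsequence, the metrics converge locally in $C^{1,\alpha}$ to the Euclidean one, in harmonic coordinates, and the hypersurfaces converge locally in $C^2$ to a complete CMC immersion. See \cite{RST} and \cite[Section 4]{MPR2}; the dimension plays no role in this argument.

\begin{lemma}\label{curv}
We have $M:=\sup_N|A|<\infty$. Moreover, there is $s_0>0$ such that every unit speed geodesic with $\nu\cdot\gamma'(0)\le-1/2$ satisfies $\nu\cdot\gamma'<0$ in $[0,s_0]$.
\end{lemma}

\begin{proof}
Suppose that $|A|(p_j)\to\infty$. Let $q_j$ maximize $|A|(1-\dist(\cdot,p_j))$, and rescale so that $|A|(q_j)=1$. Then $\sup|K|\to0$, and $|A|\le2$ in $B_{k_j^2}(q_j)$ for some integers $k_j\to\infty$.

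Let $\mu_j(r)$ be the maximum of $|h|$ in $\overline B_r(q_j)$. By the pigeonhole principle, there is $r_j\in[0,k_j^2-k_j]$ with $\mu_j(r_j+k_j)-\mu_j(r_j)\le2\sqrt m/k_j$. We may assume that $\mu_j(r_j)$ converges. If the limit is zero, let $x_j=q_j$. Otherwise, let $x_j\in\overline B_{r_j}(q_j)$ attain $\mu_j(r_j)$, and orient $\nu$ so that $h(x_j)>0$. In both cases $\liminf|A|(x_j)>0$, and $h\le h(x_j)+\e_j$ in $B_{k_j}(x_j)$ for some positive $\e_j\to0$.

By (b), the leaves through $x_j$ subconverge to a complete two-sided CMC immersion in $\R^n$ with $A\not\equiv0$. It is stable, by Lemma \ref{calib} with $t=\sqrt{\e_j}$. This contradicts (a).

If the second statement fails, there are such geodesics $\gamma_j$ with $\nu\cdot\gamma_j'(s_j)=0$ and $s_j\to0$. Rescale by $1/s_j$. By (b), the leaves through $\gamma_j(0)$ and $\gamma_j(s_j)$ subconverge to hyperplanes, one transverse and one tangent to the limit segment. Hence they cross transversally for large $j$, which is impossible in a foliation.
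\end{proof}

By the Gauss equation, the leaves have uniformly bounded sectional curvature. Given a point $y$ of a leaf, we define on that leaf
\[
\psi_y=(1+r_y^2)^{1/2},\qquad\text{where $r_y$ is the intrinsic distance to $y$.}
\]
By Hessian comparison, $\psi_y$ is touched from above at each point by a smooth function with gradient of norm at most $1$ and Hessian at most $C(M)$. The next lemma is a penalized form of Frankel's argument \cite{Fr}.

\begin{lemma}\label{chord}
Let $0<\omega<1/2$. For $i=1,2$, let $L_i$ be a leaf and let $\psi_i$ be either $0$ or a function $\psi_y$ on $L_i$. Let $\gamma$ be a unit speed geodesic of length $s>0$ from $L_1$ to $L_2$ which minimizes
\[
\text{length}+\omega\psi_1(\text{initial point})+\omega\psi_2(\text{final point})
\]
among $C^1$-close curves with endpoints nearby in these leaves.

Then, at both endpoints, the component of $\gamma'$ tangent to the leaf has norm at most $\omega$. Moreover,
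\begin{equation}\label{chordeq}
(h_1-m)+(h_2+m)e^{-2s}\le C(M)\,\omega,
\end{equation}
where $h_i=\pm h|_{L_i}$ is computed with the normal to $L_i$ pointing away from $\gamma$.
\end{lemma}

\begin{proof}
Replace $\psi_i$ by its smooth upper barrier. The first claim is the first variation formula. Let $e_1,\dots,e_m$ be parallel orthonormal fields normal to $\gamma$. Choose $V_j=e^{-t}e_j+\lambda_j(t)\gamma'$ tangent to the leaves at both endpoints, so that $|\lambda_j(0)|\le2\omega$ and $|\lambda_j(s)|\le2\omega e^{-s}$. Vary $\gamma$ along $V_j$, moving the endpoints on geodesics of the leaves. The integral in the second variation of length involves only the normal part of $V_j$. Adding over $j$ and using $K\ge-1$, we get
\[
0\le2m\int_0^se^{-2t}\,dt-h_1-h_2e^{-2s}+C\omega .\qedhere
\]
\end{proof}

From now until the end of Section \ref{secproof} we argue by contradiction. Changing the sign of $\nu$ if necessary, we assume that
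\[
h_*:=\sup_Nh\in(m,\infty).
\]
We fix the constants
\[
b=\frac14\Big(\frac{h_*^2}m-m\Big),\qquad \ell=\frac{2\pi}{\sqrt b},\qquad \alpha=\sqrt{2b},\qquad R=\ell+6+\frac{8\pi}\alpha .
\]

\begin{lemma}\label{local}
If $\e>0$ is small enough, the universal cover $\Sigma$ of every leaf with $h>h_*-\e$ satisfies
\begin{equation}\label{stab}
\int_\Sigma|\nabla\varphi|^2\ge b\int_\Sigma\varphi^2\qquad\text{and}\qquad
\int_\Sigma\Big(|\nabla\varphi|^2+\frac12\Scal_\Sigma\varphi^2\Big)\ge b\int_\Sigma\varphi^2
\end{equation}
for all $\varphi\in C^1_c$ supported in an intrinsic ball of radius $R+2$.
\end{lemma}

\begin{proof}
Take a smooth connected domain between the concentric balls $B_{R+2}$ and $B_{R+3}$ of $\Sigma$. Let $\lambda$ be the first Dirichlet eigenvalue of $-\Delta-(|A|^2-m)$ in it. Let $\varphi\ge0$ be the eigenfunction, extended by zero, with $\max\varphi=1$.

Suppose $\lambda<0$. Then $\Delta\varphi\ge-M^2\varphi$ weakly in $\Sigma$, and $\int|\nabla\varphi|^2\le M^2\int\varphi^2$. The mean value inequality under a lower Ricci bound \cite{SC} and the Bishop--Gromov inequality give $1\le C|B_{R+3}|^{-1}\int\varphi^2$, with $C=C(M,R)$. Hence $\int\varphi\le C\int\varphi^2$. Now \eqref{calibeq} with $t=\sqrt\e$ yields $-\lambda\le C\sqrt\e$.

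Thus, for small $\e$, we have $\lambda\ge-b$ and $|A|^2-m\ge h^2/m-m\ge2b$. This gives the first inequality. For the second, the Gauss equation gives $\Scal_\Sigma\ge h^2-|A|^2-m(m-1)$, whence
\[
|A|^2-m+\frac12\Scal_\Sigma\ge\frac{m+1}2\Big(\frac{h^2}m-m\Big)\ge2b .\qedhere
\]
\end{proof}

We fix $\e$ so small that Lemma \ref{local} holds, that $c_0:=h_*-\e>m$, and that \eqref{H2} applies with $c=c_0$. We denote by $D$ the corresponding bound $c/a$ for the function $d$.

\section{The topology of the leaves}

We will use the following version of a diameter estimate of Schoen and Yau; see \cite{CL2}.

(c) Let $S$ be a compact connected surface with Gauss curvature $K_S$, and let $K_0>0$. Assume that $\int(2|\nabla\xi|^2+K_S\xi^2)\ge K_0\int\xi^2$ for all $\xi$ vanishing on $\partial S$. Then $\pi\sqrt{2/K_0}$ bounds the diameter of $S$ if $\partial S=\emptyset$, and the distance to $\partial S$ otherwise.

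In this section $n=4$, and $\Sigma$ is the universal cover of a leaf with $h>c_0$. The first statement of the next lemma is a local form of the construction in \cite{CL2,CL3}. We go through its proof to obtain also the volume bound, which replaces a hypothesis on the injectivity radius.

\begin{lemma}\label{spheres}
For every $x\in\Sigma$ there is a compact connected smooth domain $\Omega$, with $B_{\ell+1}(x)\subset\Omega\subset B_R(x)$, whose boundary components are spheres of diameter at most $\ell$.

If $\Sigma$ is noncompact, then $|B_R(x)|\ge v$ for some $v>0$ depending only on $b$ and $M$.
\end{lemma}

\begin{proof}
If $\Sigma=B_R(x)$, take $\Omega=\Sigma$. Otherwise, let $w$ be the first Dirichlet eigenfunction of $-\Delta+\frac12\Scal_\Sigma$ in a smooth connected domain between $B_{R+1}(x)$ and $B_{R+2}(x)$. Its eigenvalue lies in $[b,C]$. By the Harnack inequality \cite{SC}, $\sup w\le C\inf w$ in $B_R(x)$. Here $C=C(b,M)$.

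Let $r$ be smooth, with $|r-\dist(x,\cdot)|\le1$ and $|\nabla r|\le2$. By Sard's theorem and the coarea formula, there is $r_0$ with $r_0-4\pi/\alpha\in[\ell+3,\ell+4]$ such that $r_0$ and $r_0\pm4\pi/\alpha$ are regular values and $|\{r=r_0\}|\le4|B_R(x)|$. In the band $\{|r-r_0|<4\pi/\alpha\}$ define
\[
f=-\alpha\tan\big(\alpha(r-r_0)/8\big),\qquad\text{so that}\quad|\nabla f|\le b/2+f^2/4 .
\]
Let $\Omega_0=\{r<r_0\}$. Among the sets $\Omega'$ which differ from $\Omega_0$ in a compact subset of the band, the functional
\[
\int_{\partial\Omega'}w-\int(\chi_{\Omega'}-\chi_{\Omega_0})fw
\]
has a smooth minimizer \cite{CL2}, still called $\Omega'$. Since $(\chi_{\Omega'}-\chi_{\Omega_0})f\le0$, comparison with $\Omega_0$ gives
\begin{equation}\label{areaup}
|\partial\Omega'|\le C|B_R(x)| .
\end{equation}

Let $S$ be a component of $\partial\Omega'$, with outer normal $\mathbf n$ and second fundamental form $B$. Set $k=\operatorname{tr}B$ and $p=\partial_{\mathbf n}\log w$. The first variation gives $k=f-p$, and the second variation gives
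\[
\int_Sw\Big\{|\nabla\zeta|^2+\big(D^2\log w(\mathbf n,\mathbf n)-|B|^2-\Ric_\Sigma(\mathbf n,\mathbf n)-\partial_{\mathbf n}f\big)\zeta^2\Big\}\ge0 .
\]
We substitute
\begin{align*}
|B|^2+\Ric_\Sigma(\mathbf n,\mathbf n)&=\tfrac12(\Scal_\Sigma+|B|^2+k^2)-K_S,\\
D^2\log w(\mathbf n,\mathbf n)&=(\Delta_\Sigma w-\Delta_Sw)/w-kp-p^2,
\end{align*}
and take $\zeta=w^{-1/2}\xi$, for which $\int_S(w|\nabla\zeta|^2-\zeta^2\Delta_Sw)\le\frac43\int_S|\nabla\xi|^2$. We obtain
\[
\int_S\Big(\frac43|\nabla\xi|^2+K_S\xi^2\Big)\ge\int_S\Big(\frac b2+\frac{f^2}4+\frac{p^2}2+\frac{|B|^2}2\Big)\xi^2\ge\int_S\Big(\frac b2+\frac5{12}k^2\Big)\xi^2 .
\]
The last step uses $k^2\le6(f^2/4+p^2/2)$ and $k^2\le2|B|^2$.

Taking $\xi=1$, we see that the orientable surface $S$ is a sphere and that $\int_Sk^2/4\le12\pi/5$. By (c), its diameter is at most $\ell$. Since $K_S\le C+k^2/4$, the Gauss--Bonnet formula gives $8\pi/5\le C|S|$. With \eqref{areaup}, this proves the volume bound. We take as $\Omega$ the component of $\overline{\Omega'}$ containing $x$.
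\end{proof}

We deduce a filling property, of the kind found by Gromov and Lawson \cite{GL} for positive scalar curvature.

\begin{lemma}\label{fill}
Let $\Gamma\subset\Sigma$ be compact and connected, and let $\dist(y,\Gamma)>R$. Then $y$ is separated from $\Gamma$ by an embedded sphere of diameter at most $\ell$, which is disjoint from $\Gamma$ and lies within distance $R$ of it.

Every loop in $\Sigma$ is contractible within distance $R+1$ of its image.
\end{lemma}

\begin{proof}
Let $x\in\Gamma$ be closest to $y$, and let $\Omega$ be given by Lemma \ref{spheres}. Since $\Sigma$ is simply connected and $y\notin\Omega$, some component $S$ of $\partial\Omega$ separates $y$ from $x$. A minimizing segment from $y$ to $x$ meets $S$ at a point $z$ with $\dist(z,\Gamma)=\dist(z,x)\ge\ell+1$. Hence $S\cap\Gamma=\emptyset$, and the first claim follows. Let $V_y$ be the component of $\Sigma\setminus S$ containing $y$.

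Now let $\Gamma$ be the image of a loop, and take a disc spanning the loop. The part of the disc at distance at least $R+1$ from $\Gamma$ is covered by finitely many sets $V_1,\dots,V_j$ as above. Perturb the disc slightly to make it transverse to $\partial V_1$. On the subdiscs bounded by the outermost circles in the preimage of $\partial V_1$, redefine it with values in the sphere $\partial V_1$. The new disc misses $V_1$, and the added points are within distance $R$ of $\Gamma$. Its part at distance at least $R+1$ from $\Gamma$ is thus covered by $V_2,\dots,V_j$, and we repeat the process.
\end{proof}

A \emph{vanishing cycle} is a continuous family of loops $\gamma_t$, $0\le t\le1$, moving transversally to the foliation, such that each $\gamma_t$ lies in a leaf $L_t$ and is contractible in $L_t$ if and only if $t>0$. We need the following theorem of Novikov \cite{Nov}; see also \cite{Hae} and \cite[Chapter 9]{CC}.

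(d) If a transversely oriented $C^2$ codimension one foliation of a manifold $U$ has no vanishing cycle, then $\pi_1(L)\to\pi_1(U)$ is injective for every leaf $L$, and no closed transversal is contractible in $U$.

This part of Novikov's theory is proved by studying the foliation induced on a disc in general position. It requires neither compactness of $U$ nor a restriction on its dimension.

\begin{proposition}\label{novikov}
Let $U$ be a component of $\{h>c_0\}$, and let $\widetilde U$ be its universal cover, with the lifted foliation.

Then $\widetilde U$ has no closed transversal. Each of its leaves is simply connected, closed, and embedded, and divides $\widetilde U$ into two components.
\end{proposition}

\begin{proof}
Suppose that $\gamma_t$ is a vanishing cycle in $U$, and let $t_j\downarrow0$. Each $\gamma_{t_j}$ lifts to a closed loop $\tilde\gamma_j$ in the universal cover $\Sigma_j$ of $L_{t_j}$. Covering $\gamma_0$ by finitely many foliation charts, we see that these loops are equicontinuous. By Lemma \ref{fill}, $\tilde\gamma_j$ is contractible in a ball about its base point whose radius does not depend on $j$.

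The pointed immersions $\iota_j:\Sigma_j\to N$ are complete and CMC, they satisfy $|A|\le M$, and their base points converge. Hence a subsequence converges to a pointed complete connected immersion $\iota:\Sigma_\infty\to N$. That is, larger and larger balls of $\Sigma_j$ are identified with domains exhausting $\Sigma_\infty$, in such a way that $\iota_j\to\iota$ locally in $C^2$. The limit is tangent to $\F$, so it takes values in $L_0$. Under these identifications, the $\tilde\gamma_j$ become contractible loops of $\Sigma_\infty$. They subconverge uniformly to a loop $\tilde\gamma$ with $\iota\circ\tilde\gamma=\gamma_0$. Thus $\tilde\gamma$ is contractible in $\Sigma_\infty$, and $\gamma_0$ is contractible in $L_0$, a contradiction.

By (d), the leaves of $\widetilde U$ are simply connected and there is no closed transversal. Consequently a leaf meets each foliation chart in at most one plaque, and so it is closed and embedded. It separates because $\widetilde U$ is simply connected.
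\end{proof}

\section{Proof of the mean curvature bound}\label{secproof}

Let $\widetilde U$ be the universal cover of a component of $\{h>c_0\}$. We call $E\subset\widetilde U$ an \emph{inner region} if it is a closed connected $n$-dimensional submanifold, complete for its intrinsic distance $d_E$, whose boundary is a nonempty union of leaves along which $\nu$ points outwards.

Theorem \ref{hardy} applies to all inner regions, with the same constants. The choice $\eta=1$ in \eqref{H2} shows that $E$ is noncompact. Since $d\le D$, also $\partial E$ is noncompact.

\begin{lemma}\label{exist}
For some component $U$ of $\{h>c_0\}$, the cover $\widetilde U$ contains an inner region.
\end{lemma}

\begin{proof}
First, $h$ is not constant. Otherwise, let $m<\beta<h_*$ and $\varphi=e^{-\beta\dist(\cdot,x_0)}$, which is integrable in $N$ by Bishop's inequality. Then $h_*\int\varphi=-\int\nu\cdot\nabla\varphi\le\beta\int\varphi$, which is absurd.

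Next we find a closed leaf. In suitable local coordinates, the plaques are graphs $x_n=w(x',t)$ over $\{|x'|\le1\}$, with $w\in C^2$, $w(0,t)=t$, and $\nu$ pointing upwards. Here $h=\bar h(t)$. For $t_1<t_2$, the function $z=w(\cdot,t_2)-w(\cdot,t_1)>0$ solves an elliptic equation with uniformly bounded coefficients,
\[
-a^{ij}z_{ij}+a^iz_i+a^0z=\bar h(t_2)-\bar h(t_1).
\]
The function $z+2z(0)|x'|^2$ has an interior minimum. At that point $z\le z(0)$, $|Dz|\le4z(0)$, and $D^2z\ge-4z(0)$. Hence $\bar h(t_2)-\bar h(t_1)\le C(t_2-t_1)$. Thus the continuous function $\bar h$ has bounded variation, and it takes almost every value only finitely many times. Using countably many charts, we find a value $c\in(c_0,h_*)$ of $h$ for which $\{h=c\}$ is locally a finite union of plaques. Let $L$ be one of its components. It is a closed embedded leaf, and so it separates $N$. Let $E_0$ be its closed side for which $\nu$ is the outer normal.

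We claim that $h\ge c$ in $E_0$. Let $L'$ be a leaf in the interior of $E_0$, fix $y\in L'$, and minimize $\dist(\cdot,L)+\omega\psi_y$ on $L'$. Apply Lemma \ref{chord} to a shortest segment from $L$ to the minimum point. We have $h_1=c$ and $h_2\ge-|h(L')|$, and hence
\[
(|h(L')|-m)\,e^{-2s}\ge c-m-C\omega .
\]
Letting $\omega\downarrow0$, we get $|h(L')|\ge c$. The claim follows because $E_0$ is connected.

Thus $E_0$ lies in a component $U$ of $\{h>c_0\}$. Any component of its preimage in $\widetilde U$ is an inner region.
\end{proof}

To cut an inner region along a sphere in its boundary, we compare $d_E$ with the intrinsic distance $d_\partial$ of $\partial E$. The latter is infinite between different components.

\begin{lemma}\label{arc}
Let $E$ be an inner region. Then, for every $s\ge0$,
\[
F(s):=\sup\{d_\partial(y_1,y_2):\ y_1,y_2\in\partial E,\ d_E(y_1,y_2)\le s\}<\infty .
\]
In particular, $\partial E$ is a single leaf.
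\end{lemma}

\begin{proof}
Fix $\omega<1/2$ such that $C(M)\omega<c_0-m$ in \eqref{chordeq}, and let $s_1=\min\{s_0,\omega/3\}$. Setting $F(s)=0$ for $s<0$, it suffices to prove that $F(s)\le2+2F(s-s_1)$.

Let $d_E(y_1,y_2)\le s$, and let $(z_1,z_2)$ minimize
\[
d_E(z_1,z_2)+\omega\psi_{y_1}(z_1)+\omega\psi_{y_2}(z_2)\qquad\text{subject to } d_\partial(z_i,y_i)\le1 .
\]
Then $d_E(z_1,z_2)\le s$, and we must show that $d_\partial(z_1,z_2)\le2F(s-s_1)$. This is clear if $z_1=z_2$. It is also clear if $d_\partial(z_i,y_i)=1$ for some $i$, since then $d_E(z_1,z_2)\le s-\omega/3$.

In the remaining case, let $\gamma$ be a unit speed shortest path in $E$ from $z_1$ to $z_2$. For small $t>0$ we have $\gamma(t)\notin\partial E$. Indeed, otherwise $d_\partial(z_1,\gamma(t))\le2t$, and replacing $z_1$ by $\gamma(t)$ would decrease the functional. The same holds near $z_2$.

If $\gamma$ met $\partial E$ only at its endpoints, it would be a geodesic, and \eqref{chordeq} would hold with $h_1,h_2>c_0$. This is excluded by the choice of $\omega$. Thus there is a first intermediate time $t_1$ with $\gamma(t_1)\in\partial E$. On $[0,t_1]$ the path is a geodesic. The first variation gives $\nu\cdot\gamma'(0)\le-1/2$, while $\nu\cdot\gamma'(t_1^-)\ge0$. By Lemma \ref{curv}, $t_1>s_0$. The same argument applies from the other endpoint. Hence $\gamma(t_1)$ divides $\gamma$ into two arcs of length at most $s-s_0$, as required.
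\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Sigma$ be as in Lemma \ref{local}. If $n=2$, then $\Sigma=\R$ and the first inequality in \eqref{stab} fails, since $R>2\pi/\sqrt b$. If $n=3$, the second inequality in \eqref{stab} and (c) show that $\Sigma$ is contained in a ball of radius $R+1$. Then $\varphi=1$ contradicts the first inequality.

Let $n=4$. Let $E$ be given by Lemma \ref{exist}, and let $L=\partial E$. The boundary of every inner region is a noncompact simply connected leaf, by Lemma \ref{arc} and Proposition \ref{novikov}. Hence Lemmas \ref{spheres} and \ref{fill} apply to it. In particular, $|L|=\infty$.

\smallskip
\emph{Step 1: cutting $E$.} Let $S\subset L$ be an embedded sphere of diameter at most $\ell$. Let $\Sigma_1,\Sigma_2$ be its two closed sides in $L$, and let $d_i=d_E(\cdot,\Sigma_i)$. We split $E$ into
\[
P_1=\{d_2-d_1>1\},\qquad W=\{|d_1-d_2|\le1\},\qquad P_2=\{d_1-d_2>1\}.
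\]
Recall that $\min\{d_1,d_2\}=d\le D$. If $x\in W$, its closest points in $\Sigma_1$ and in $\Sigma_2$ are at distance at most $2D+2$ from each other. So they are joined in $L$ by a path of length at most $T:=F(2D+2)$, which must meet $S$. Therefore $W$ is covered by minimizing normal segments, of length at most $D$, issuing from $\{d_\partial(\cdot,S)\le T\}$. Along them the Jacobian of the normal exponential map is at most $1$. By Bishop's inequality in $L$, the compact set $W$ has volume bounded independently of $S$.

Let $\eta$ be the truncation of $(d_2-d_1+1)/2$ to $[0,1]$. It is $1$-Lipschitz, equal to $1$ in $P_1$, and equal to $0$ in $P_2$. Using $\eta$ or $1-\eta$ in \eqref{H2}, we see that every inner region $E'\subset E$ satisfies
\begin{equation}\label{key}
E'\cap P_i\ \text{ bounded}\qquad\Longrightarrow\qquad|\partial E'\cap P_i|\le C_1,
\end{equation}
with $C_1$ independent of $E'$ and $S$.

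\smallskip
\emph{Step 2: some such sphere has two noncompact sides.} Suppose not. Take a geodesic ray of $L$ starting at a point $x$, and let $j>T$. By Lemma \ref{fill}, some sphere $S$ of diameter at most $\ell$ separates the intrinsic ball $\overline B_j(x)$ from a tail of the ray. The side $\Sigma_1$ containing the ball must be compact, and hence $P_1\subset\{d_1\le D\}$ is bounded. Since $B_{j-T}(x)\subset L\cap P_1$, \eqref{key} gives $|B_{j-T}(x)|\le C_1$. As $j\to\infty$, this contradicts $|L|=\infty$.

From now on we fix $S$ with two noncompact sides. Then $P_1$ and $P_2$ are unbounded.

\smallskip
\emph{Step 3.} We claim that there is $\rho>D$ with the following property. \emph{If an inner region $E'\subset E$ meets the compact set
\[
Z_i=\{x\in P_i:\ d_E(x,W)=\rho\},
\]
then $\partial E'\cap P_i$ is unbounded.}

Assume that $E'$ meets $Z_i$ and that $\partial E'\cap P_i$ is bounded. Every point of $E'$ is within distance $D$ of $\partial E'$. Hence $E'\cap P_i$ is bounded, and $\partial E'\cap P_i$ contains a point at distance at least $\rho-D$ from $W$. Since $\partial E'$ is connected and unbounded, it contains a path which starts at this point and stays in $P_i$ until it reaches $W$. Choose points on this path at distances $3R,6R,9R,\dots$ from $W$. The intrinsic balls of $\partial E'$ of radius $R$ about them are disjoint and lie in $P_i$. By Lemma \ref{spheres} and \eqref{key},
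\[
\Big(\frac{\rho-D}{3R}-1\Big)v\le C_1 .
\]
This is false for $\rho$ large, and the claim follows.

\smallskip
\emph{Step 4: a minimal region.} Let $\mathcal B$ be the family of inner regions $E'\subset E$ which meet both $Z_1$ and $Z_2$. It contains $E$. We show that it has a minimal element for inclusion.

Let $E_\infty$ be the intersection of a chain in $\mathcal B$, and let $Q$ be the compact set $\{d_E(\cdot,W)\le\rho\}$. For each member $E'$ of the chain, $E'\cap Q$ contains a path from $Z_1$ to $Z_2$. It follows that some component of $E_\infty\cap Q$ meets both $Z_1$ and $Z_2$. Indeed, otherwise $E_\infty\cap Q$ would be covered by two disjoint open sets, one missing $Z_1$ and the other missing $Z_2$. By compactness, they would cover some $E'\cap Q$.

Consider a foliation chart $B^3\times(-1,1)$, with $\nu$ pointing upwards. An inner region meets it in the empty set, in the whole chart, or in a set $B^3\times(-1,t]$. The same is then true of $E_\infty$. Hence the components of the closed set $E_\infty\subset E$ are inner regions, and one of them belongs to $\mathcal B$. By Zorn's lemma, $\mathcal B$ has a minimal element $E'$.

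\smallskip
\emph{Step 5: conclusion.} By Step 3, the leaf $L'=\partial E'$ meets both relatively open sets
\[
O_i=\{x\in P_i:\ d_E(x,W)>\rho\},\qquad i=1,2 .
\]
Take a path in $L'$ from a point $p\in O_1$ to $O_2$. Let $p_t$ be obtained from $p$ by the flow of $-\nu$, and let $L_t\subset E'$ be the leaf through $p_t$. For small $t>0$, the path lifts to a nearby path in $L_t$. Thus $L_t$ meets $O_1$ and $O_2$, and hence also $Z_1$ and $Z_2$.

By Proposition \ref{novikov}, $L_t$ separates $\widetilde U$. Let $E_t$ be its closed side for which $\nu$ is the outer normal. The flow line of $\nu$ from $p_t$ to $p$ leaves $E_t$ and cannot return to it, so $p\notin E_t$. Hence $E_t\cap L'=\emptyset$. Since $E_t$ is connected and contains $p_t$, it is strictly contained in $E'$. Therefore $E_t\in\mathcal B$, contradicting the minimality of $E'$.
\end{proof}

\section{Optimality of the dimension}

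In dimension $5$, a leaf such as $\HH^2\times S^2$ can have positive scalar curvature, a spectral gap, and only one end. We foliate the inside of such a tube in the manner of a Reeb component.

\begin{proof}[Proof of Proposition \ref{example}]
\emph{The metric.} Let $k=\lfloor m/2\rfloor\ge2$, $l=m-k$, $j=l-k\in\{0,1\}$, and $\gamma=j/(2l)\le1/6$. Write $T=\tanh t$ and $\rho(t)=e^{-\gamma T^2/2}\sinh t$. On $\R^{l+1}\times\R\times\R^{k-1}$, with $t$ the radius in the first factor, consider the smooth complete metric
\[
g=dt^2+\rho^2g_{S^l}+\cosh^2t\,(ds^2+e^{2s}|dz|^2).
\]
Its curvature operator is diagonal, with eigenvalues $-1$,
\[
-\frac{\rho''}\rho=-1+\gamma(1-T^2)^2(3-\gamma T^2),\qquad -\frac{T\rho'}\rho=-1+\gamma T^2(1-T^2),
\]
and $(1-\rho'^2)/\rho^2$. The last one is an average of $-\rho''/\rho$, because $(1-\rho'^2)'=-(\rho''/\rho)(\rho^2)'$. Thus $-1\le K\le-1+3\gamma\le-1/2$, and $K\equiv-1$ if $n$ is odd.

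On the tube of radius $t$, the function $h$ equals $q(t)=kT+l\rho'/\rho$, and
\[
q'=-T^{-2}(1-T^2)^2\,(k+j+3jT^2/2)<0 .
\]
Hence $q$ decreases to $m$, and $|q'|\le Ce^{-4t}$ for $t\ge1$.

\smallskip
\emph{The leaves.} A graph $s=S(t)$ with $S'=\tan\theta/\cosh t$ has unit normal $\nu=\sin\theta\,\partial_t-\cos\theta\,\partial_s/\cosh t$. Given $\tau>0$, it has $h=q(\tau)$ if
\begin{equation}\label{ode}
(\sin\theta)'+q\sin\theta-p\cos\theta=q(\tau),\qquad\text{where } p=\frac{k-1}{\cosh t}.
\end{equation}
We impose $\theta(0)=S(0)=0$. With $\mu=\rho^l\cosh^kt$, the equation becomes
\[
\sin\theta=\frac1\mu\int_0^t\mu\,\big(q(\tau)+p\cos\theta\big).
\]
Near $t=0$ this is solved by a contraction, among functions analytic in $(t,\tau)$ and odd in $t$. Hence $S=S(t,\tau)$ is smooth across $\{t=0\}$. The solution continues, with $\theta>0$, as long as $\theta<\pi/2$.

We claim that, for large $\tau$, the angle $\theta$ reaches $\pi/2$ exactly at $t=\tau$. The function $y=1-\sin\theta$ satisfies
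\[
y'=q(t)-q(\tau)-qy-p\sqrt{y(2-y)}\le q(t)-q(\tau)-4y-e^{-t}\sqrt y ,
\]
where we used $m\ge4$ and $k\ge2$. It cannot tend to $0$ at some $t<\tau$, since $y'$ would have a positive limit there. Next, let $\beta=\Lambda(e^{-2t}-e^{-2\tau})$. We fix first $\Lambda$ large and then $\tau_1$ large. For $\tau\ge\tau_1$ and $1\le t<\tau$, we then have $\beta(1)\ge1$ and
\[
(\beta^2)'+4\beta^2+e^{-t}\beta=\beta\,(e^{-t}-4\Lambda e^{-2\tau})\ge\frac{e^{-t}\beta}2>\frac{Ce^{-2t}\beta}\Lambda\ge q(t)-q(\tau).
\]
Thus $0<y\le\beta^2$ in $[1,\tau)$, which proves the claim.

It follows that $S(t,\tau)\ge C^{-1}\log\frac1{\tau-t}-C$, locally uniformly in $\tau\ge\tau_1$. Moreover, $\zeta=\partial_\tau\sin\theta$ solves $(\mu\zeta)'+p\tan\theta\,\mu\zeta=\mu q'(\tau)<0$ with $\zeta(0)=0$. Hence $\partial_\tau S\le0$.

\smallskip
\emph{The foliation.} Let $\tau_2=\tau_1+1$ and $\sigma(\tau)=(\tau-\tau_1)^{-1}-(\tau_2-\tau)^{-1}$. Define
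\[
L_\tau=\begin{cases}\{t<\tau,\ s=S(t,\tau)+\sigma(\tau)\}&\text{if }\tau_1<\tau<\tau_2,\\ \{t=\tau\}&\text{if }\tau\ge\tau_2 .\end{cases}
\]
For fixed $t<\tau_2$, the function $\tau\mapsto S(t,\tau)+\sigma(\tau)$ has negative derivative and maps $(\max\{t,\tau_1\},\tau_2)$ onto $\R$. Thus the $L_\tau$ are the level sets of a function $u$, which is a smooth submersion outside $\{t=\tau_2\}$.

It remains to check smoothness across this tube. As functions of $s$, the profiles solve the autonomous system
\[
\frac{dt}{ds}=\cosh t\cot\theta,\qquad\frac{d\theta}{ds}=\frac{\cosh t}{\sin\theta}\big(q(\tau)-q\sin\theta+p\cos\theta\big),
\]
and converge to its equilibrium $(\tau,\pi/2)$. The linearization there has trace $1-k<0$ and determinant $-q'(\tau)\cosh^2\tau>0$, so the equilibrium is a sink. Write the profile as $t=\tau-r(s,\tau)$. By the variational equations, $r$ and all its derivatives in $(s,\tau)$ decay exponentially as $s\to\infty$, uniformly for $\tau$ near $\tau_2$.

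For $\tau<\tau_2$, the leaf $L_\tau$ is given by $t=\tau-r(s-\sigma(\tau),\tau)$. For bounded $s$, the last term vanishes to infinite order as $\tau\uparrow\tau_2$. By the inverse function theorem, $u$ is smooth near $\{t=\tau_2\}$, with $\partial_tu=1$ on it. Hence the $L_\tau$ form a $C^\infty$ foliation, and $H=q(\tau)/m>1$ on $L_\tau$.
\end{proof}

\end{document}
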